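\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\VR}{VR}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Area}{Area}

\title[Finiteness properties of irreducible lattices]{Higher finiteness properties and Dehn functions of irreducible lattices in products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
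We prove that an irreducible lattice in a product of $n$ locally compact groups of type $C_{n-1}$ is of type $F_{n-1}$. In particular, every irreducible lattice in a product of three or more compactly presented groups is finitely presented. If there are at least three factors and they act geometrically on CAT(0) spaces, for instance on cube complexes or on connected median spaces of finite rank, the Dehn function of the lattice is at most quadratic. Both bounds on the number of factors are sharp. No arithmeticity or integrability is assumed: reduction theory is replaced by a recurrence theorem for random walks along the factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of Margulis's theory of higher rank lattices \cite{Margulis} remains true for irreducible lattices in products of arbitrary locally compact groups. This is the content of the superrigidity theorems of Shalom \cite{Shalom} and Monod \cite{Monod}, and of the normal subgroup theorem of Bader and Shalom \cite{BS}. For non-uniform lattices these results need hypotheses on the cusps, such as square-integrability. Boundary theory can avoid such hypotheses, as shown by Chatterji, Fern\'os and Iozzi for cube complexes \cite{CFI}, by Bader and Furman for algebraic targets \cite{BF}, and by Ma and Messaci for median spaces of finite rank \cite{MM}.

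These theorems describe the actions of a non-uniform lattice, but they do not describe its cusps, and they leave open whether it is finitely presented. For arithmetic groups such questions are answered by reduction theory \cite{BorelSerre,Stuhler,BKW,BEW,LY}, which has no counterpart in a general product. This paper shows that \textbf{irreducibility alone} controls the topology of the lattice in all dimensions below the number of factors.

\subsection{Statement of the results}
Let $G=G_1\times\dots\times G_n$, with $n\geq2$, be a product of locally compact second countable groups. As in \cite{MM}, a lattice $\Gamma<G$ is \textbf{irreducible} if its projection to $\prod_{j\neq i}G_j$ is dense for every $i$.

\subsubsection{Finiteness properties}
A group is of \textbf{type $F_m$} if it has a classifying space with finite $m$-skeleton. The analogue for locally compact groups is \textbf{type $C_m$}, due to Abels and Tiemeyer \cite{AT}. Type $C_1$ means compactly generated and type $C_2$ means compactly presented. A product is of type $C_m$ when its factors are.

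\begin{theorem}[Theorem \ref{thm_finiteness}]\label{intro_finiteness}
Let $1\leq m\leq n-1$. If $G$ is of type $C_m$, then every irreducible lattice in $G$ is of type $F_m$.

In particular, every irreducible lattice in a product of at least three compactly presented groups is finitely presented.
\end{theorem}

The substance of this paper lies in the range $m\geq 2$. The bound $m\leq n-1$ cannot be improved. Indeed, together with a theorem of Gandini \cite{Gandini}, Theorem \ref{intro_finiteness} determines the finiteness length of irreducible lattices on products of trees.

\begin{corollary}\label{intro_trees}
Let each $G_i$ be a closed subgroup of the automorphism group of a locally finite tree, acting cocompactly. Then every non-uniform irreducible lattice in $G$ is of type $F_{n-1}$ and not of type $F_n$.
\end{corollary}

For $\SL_2$ over rings of $S$-integers in function fields this is a theorem of Stuhler \cite{Stuhler}. The Rank Theorem of Bux, K\"ohl and Witzel \cite{BKW} gives the finiteness length of general $S$-arithmetic groups in positive characteristic.

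\subsubsection{Dehn functions}
An isometric action is \textbf{geometric} if it is continuous, proper and cocompact.

\begin{theorem}[Theorem \ref{thm_dehn}]\label{intro_dehn}
Assume that $n\geq3$ and that each $G_i$ acts geometrically on a proper CAT(0) space. Then every irreducible lattice in $G$ has at most quadratic Dehn function.
\end{theorem}

The theorem applies to groups acting geometrically on proper connected median spaces of finite rank, since these carry a canonical CAT(0) metric \cite{Bowditch}. It fails for $n=2$: the group $\mathrm{PSL}_2(\ZZ[1/p])$ has exponential Dehn function \cite{Taback}. It also gives information on arithmetic groups.

\begin{corollary}\label{intro_arithmetic}
Let $\mathbf G$ be a simply connected, absolutely almost simple group over a global field $k$, and let $\Sigma$ be a finite set of places containing the archimedean ones. If $\mathbf G(k_v)$ is non-compact for at least three places $v\in\Sigma$, then $\mathbf G(\mathcal O_\Sigma)$ has at most quadratic Dehn function.
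\end{corollary}

Examples are $\SL_2(\ZZ[1/6])$ and $\SL_2(\FF_q[x,x^{-1},(x+1)^{-1}])$. The quadratic bound is predicted by the distortion conjecture of Bux and Wortman \cite{BW}. For lattices in real Lie groups it is due to Dru\c tu \cite{Drutu} in $\mathbb Q$-rank one and to Leuzinger and Young \cite{LY} in general. In the presence of non-archimedean places, the best general bound known to us in the setting of Corollary \ref{intro_arithmetic} is the polynomial one of Bestvina, Eskin and Wortman \cite{BEW}. Example \ref{exm_hnn} applies the theorems to lattices defined as HNN extensions.

Both theorems rest on the following substitute for reduction theory. Here $P_i$ is the averaging operator of a random walk on $\Gamma\backslash G$ which moves along the factor $G_i$ only.

\begin{theorem}[Theorem \ref{thm_recurrence}]\label{intro_recurrence}
Let $G$ be compactly generated and let $\Gamma<G$ be an irreducible lattice. There are a proper function $V:\Gamma\backslash G\to[1,\infty)$ and constants $C$ and $\lambda<1$ such that $P_i^tV\leq C(\lambda^tV+1)$ for all $i$ and all $t\geq0$.
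\end{theorem}

For semisimple Lie groups, functions of this kind were constructed by Eskin and Margulis \cite{EM} from the geometry of numbers.

\subsection{Scope of the results}
Density of the projections to the individual factors would not suffice in Theorem \ref{intro_finiteness}. The square of $\SL_2(\FF_q[x,x^{-1}])$ is a lattice in a product of four groups, is dense in each of them, and is not finitely presented. Our method counts factors and does not see their rank, so it does not recover the full Rank Theorem. We do not treat higher dimensional filling functions.

\subsection{Outline of the proof}
\subsubsection{Recurrence (Section \ref{section_recurrence})}
Fix a bounded open set in $\Gamma\backslash G$ and consider the time that the walk along $G_i$ needs to reach it. Two walks that start at $x$ and $xg$, with $g$ in another factor, and use the same increments stay at bounded distance forever. Hence the mean hitting time for one factor is Lipschitz along all the others. The same coupling transports inequalities from a bounded shell to the whole region beyond it. Using this once, we obtain an exponential moment for a hitting time. Using it again, we show that this exponential moment is the function $V$.

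\subsubsection{Finiteness (Sections \ref{section_pushing} and \ref{section_finiteness})}
A piece of a complex on which the $j$-th coordinate is constant can be translated along a random path in $G_j$, and this lowers $V$. A complex of dimension less than $n$ is covered by $n$ families of separated pieces, as in Ostrand's work in dimension theory \cite{Ostrand}. We make the $j$-th coordinate constant on the pieces of the $j$-th family and translate them. Every point is then lowered by at least one factor. The resulting map pushes fillings out of the cusps, in the spirit of \cite{ABDDY}.

\subsubsection{Dehn functions (Section \ref{section_dehn})}
We perform the same construction at all scales of a Whitney decomposition of a disc. This gives a filling on which $V$ is bounded on average, and such a filling can be pushed into the thick part at a bounded multiplicative cost. The idea of filling at random and then correcting goes back to Leuzinger and Young \cite{LY}.

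\subsection{Organization of the paper}
Section \ref{section_preliminaries} collects background. Section \ref{section_recurrence} proves Theorem \ref{intro_recurrence}, and Section \ref{section_pushing} constructs the pushing map. Theorems \ref{intro_finiteness} and \ref{intro_dehn} are proved in Sections \ref{section_finiteness} and \ref{section_dehn}. Section \ref{section_applications} contains the corollaries and an example.

\section{Coarse geometry and random walks}\label{section_preliminaries}

From now on, $G=G_1\times\dots\times G_n$ is compactly generated, $n\geq2$, and $\Gamma<G$ is an irreducible lattice. We write $G_i'=\prod_{j\neq i}G_j$.

\subsection{Word metrics and nets}
In each $G_i$ fix an open, symmetric, relatively compact generating set $S_i$ containing the identity. Put $S=\prod_iS_i$ and $S_i'=\prod_{j\neq i}S_j$. Let $|g|=\max_i|g_i|$ be the word length with respect to $S$, and let $d(x,y)=|x^{-1}y|$. The restriction of $d$ to $\Gamma$ is a proper left invariant metric.

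Choose a maximal subset $\Lambda_i\subseteq G_i$ whose points are at mutual distance at least $2$, and put $\Lambda=\prod_i\Lambda_i$. Comparing Haar measures shows that the balls of $\Lambda$ of any given radius have uniformly bounded cardinality. Fix maps $q_i:G_i\to\Lambda_i$ which move points by at most $1$ and are the identity on $\Lambda_i$. We write $q=(q_1,\dots,q_n)$.

\subsection{Rips complexes}
For a metric space $Y$, let $\VR_r(Y)$ be the simplicial complex whose simplices are the finite subsets of diameter at most $r$.

\begin{defi}
The space $Y$ is \textbf{\textit{coarsely $(m-1)$-connected}} if for every $r$ there is $r'\geq r$ such that every continuous map from a sphere of dimension at most $m-1$ to $\VR_r(Y)$ is null-homotopic in $\VR_{r'}(Y)$. The group $G$ is of \textbf{\textit{type $C_m$}} if $(G,d)$ is coarsely $(m-1)$-connected.
\end{defi}

This property is invariant under coarse equivalence, and it holds for all $m$ in CAT(0) spaces. We use Brown's criterion in the following form.

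\begin{thm}[\cite{Brown,AT}]\label{thm_brown}
A countable group with a proper left invariant metric is of type $F_m$ if and only if it is coarsely $(m-1)$-connected.
\end{thm}

\subsection{Random walks along the factors}
Let $\Omega=\Gamma\backslash G$, with its right $G$-action and its invariant probability measure $\nu$. We identify functions on $\Omega$ with left $\Gamma$-invariant functions on $G$. A subset of $\Omega$ is \textbf{\textit{bounded}} if it is relatively compact.

Let $\mu_i$ be the normalized Haar measure of $S_i$. It is symmetric, because a group with a lattice is unimodular. The \textbf{\textit{$G_i$-walk}} from $x$ is the process $xw_t$, where $w_t=g_1\cdots g_t$ and the $g_k$ are independent with law $\mu_i$. Its averaging operator is
\[
P_if(x)=\int f(xg)\,d\mu_i(g).
\]
The operators $P_i$ commute and are self-adjoint on $L^2(\Omega)$. Their product $A=P_1\cdots P_n$ is the average over $S$.

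\begin{lem}\label{lem_basic}
\begin{enumerate}
\item For $k\geq2$, the measure $\mu_i^{*k}$ has a continuous density which is positive on $S_i^k$.
\item Every $G_i$-orbit is dense in $\Omega$, and $P_i^tf\to\int f\,d\nu$ in $L^1$ for every $f\in L^1(\Omega)$.
\item For every bounded $E\subseteq\Omega$ there is $C_E$ such that $Af\leq C_E\int_{ES}f\,d\nu$ on $E$, for every Borel function $f\geq0$.
\end{enumerate}
\end{lem}
\begin{proof}
The first item holds because $S_i$ is open and relatively compact. The third holds because the fibres of the maps $S\to\Omega$, $g\mapsto xg$, have bounded cardinality for $x\in E$.

By irreducibility $\Gamma G_i$ is dense in $G$. As $G_i$ is normal, all its orbits in $\Omega$ are dense. A $G_i$-invariant function in $L^2(\Omega)$ is a function on $G_i'$ invariant under a dense subgroup, so it is constant. If $P_if=\pm f$ in $L^2$, then $f(\cdot\,g)=\pm f$ for almost all $g\in S_i$, and by continuity for all $g\in S_i$. So the eigenvalue $-1$ does not occur, and the eigenvalue $1$ occurs only for constants. The spectral theorem gives the convergence in $L^2$, and density gives it in $L^1$.
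\end{proof}

The product structure enters through the next lemma.

\begin{lem}[Coupling]\label{lem_coupling}
Let $O\subseteq\Omega$ be open and let $\tau(x)\geq0$ be the first time at which the $G_i$-walk from $x$ lies in $O$. Put $h(x)=\EE\,\tau(x)$ and $u(x)=\EE\,e^{\theta\tau(x)}$, where $\theta>0$. Let $\sigma$ be an almost surely finite stopping time and put $Y=xw_\sigma$. Then for all $g\in G_i'$,
\[
h(xg)\leq\EE\big[\sigma+h(Yg)\big],\qquad u(xg)\leq\EE\big[e^{\theta\sigma}u(Yg)\big].
\]
Both are equalities if $g=e$ and $\sigma\leq\tau(x)$.
\end{lem}
\begin{proof}
Run the walks from $x$ and $xg$ with the same increments. Since $g$ commutes with $w_t$, the second walk is at $Yg$ at time $\sigma$. Apply the strong Markov property.
\end{proof}

\section{Recurrence along the factors}\label{section_recurrence}

The aim of this section is the following theorem.

\begin{thm}\label{thm_recurrence}
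There are a Borel function $V:\Omega\to[1,\infty)$ and constants $C_0\geq1$ and $\lambda\in(0,1)$ such that:
\begin{enumerate}
\item the sublevel sets of $V$ are bounded;
\item $V(xg)\leq C_0^{|g|}V(x)$ for all $x\in\Omega$ and $g\in G$;
\item $P_1^{t_1}\cdots P_n^{t_n}V\leq C_0(\lambda^{t_1+\dots+t_n}V+1)$ everywhere, for all integers $t_i\geq0$.
\end{enumerate}
\end{thm}

Fix a non-empty bounded open set $K_0\subseteq\Omega$ and put $K=K_0S$. Define the \textbf{\textit{depth}} of a point by
\[
D(x)=\min\{k\geq0 \mid x\in KS^k\}.
\]
Its sublevel sets are bounded and open, and $|D(xg)-D(x)|\leq|g|$. Let $\tau_i(x)$ be the first time at which the $G_i$-walk from $x$ lies in $K$, and put $h_i(x)=\EE\,\tau_i(x)$. We need three lemmas about these functions.

\subsection{Mean hitting times}

\begin{lem}\label{lem_locally_bounded}
The function $h_i$ is bounded on bounded sets.
\end{lem}
\begin{proof}
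Write $P=P_i$, and let $h$ be the mean hitting time of $K_0$ for the $G_i$-walk. The function $\varphi=1_{K_0}(1+Ph)$ is the mean return time to $K_0$, so $\int\varphi\,d\nu\leq1$ by Kac's lemma. We have $Ph\leq h+\varphi$, and hence $P^Nh\leq h+\sum_{t<N}P^t\varphi$. Since $h$ vanishes on $K_0$, we get $\int_{K_0}P^Nh\,d\nu\leq N$.

The functions $P^N1_{K_0}$ are lower semicontinuous. By Lemma \ref{lem_basic}, the sets on which they are positive increase with $N$ and cover $\Omega$. So for every compact $E$ there are $N$ and $c>0$ with $P^N1_{K_0}\geq c$ on $E$. Then
\[
c\int_Eh\,d\nu\leq\int h\,P^N1_{K_0}\,d\nu=\int_{K_0}P^Nh\,d\nu\leq N .
\]
Thus $h$ is locally integrable.

If $g\in S_i'$ and $ygw_t\in K_0$, then $yw_t\in K$. Hence $h_i(y)\leq h(yg)$ for all $y\in\Omega$ and $g\in S_i'$. It follows that $h_i\leq1+Ph_i\leq1+Ah$, and Lemma \ref{lem_basic}(3) concludes the proof.
\end{proof}

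\begin{lem}\label{lem_linear}
There are constants $C_1,C_2\geq1$ such that, for all $i$, all $x\in\Omega$ and all $g\in G_i'$,
\[
|h_i(xg)-h_i(x)|\leq C_1|g|,\qquad D(x)\leq h_i(x)\leq C_2D(x).
\]
\end{lem}
\begin{proof}
Let $C_1\geq1$ bound all the $h_i$ on $KS$. For $g\in S_i'$, Lemma \ref{lem_coupling} with $\sigma=\tau_i(x)$ gives $h_i(xg)\leq h_i(x)+C_1$. This proves the first inequality. We have $D\leq h_i$ because one step changes $D$ by at most $1$.

Write $x=yg_ig'$ with $y\in K$, $g_i\in G_i$, $g'\in G_i'$ and $|g_i|,|g'|\leq D(x)$. Put $z=yg_i$ and choose $j\neq i$. The first inequality gives $h_j(z)\leq C_1D(x)$. So there is $a\in G_j$ with $za\in K$ and $|a|\leq C_1D(x)$. The first inequality now gives $h_i(z)\leq C_1^2D(x)$, and then $h_i(x)\leq(C_1+C_1^2)D(x)$.
\end{proof}

\subsection{An exponential moment}

\begin{lem}\label{lem_exponential}
There are an integer $t\geq2$ and $\theta>0$ with the following property. If $\tau'(x)$ is the first time at which the $G_1$-walk from $x$ lies in $K'=\{D<t\}$, then $\EE\,e^{\theta\tau'(x)}$ is bounded on bounded sets.
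\end{lem}
\begin{proof}
Write $P=P_1$ and $h=h_2$. For integers $J,t\geq2$, consider the operator
\[
Q=\frac1J\sum_{k=1}^JP^{2^kt}.
\]

\textit{\textbf{Claim 1:} One can choose $J$ and $t$ so that $Qh\leq h-1$ on $\{D=t\}$.}

We have $D\leq1+AD$, and so $P^sD\leq1+AP^sD$. On $KS$ we have $P^sD=P^s\min(D,s+1)$. By Lemma \ref{lem_basic}(3) and the invariance of $\nu$, for $y\in K$ and $s\leq R$,
\[
P^sD(y)\leq\varepsilon(R):=1+C_K\int\min(D,R+1)\,d\nu .
\]
By dominated convergence, $\varepsilon(R)/R\to0$.

Let $D(y)=t$ and $R\geq t$. Applying the strong Markov property at time $\tau_1(y)$ gives
\[
P^RD(y)\leq\varepsilon(R)+2R\,\PP(\tau_1(y)>R).
\]
Moreover $\sum_k2^kt\,\PP(\tau_1(y)>2^kt)\leq2h_1(y)\leq2C_2t$. Therefore
\[
Qh(y)\leq C_2\,QD(y)\leq C_2\,\varepsilon(2^Jt)+\frac{4C_2^2t}{J}.
\]
Choose first $J$ and then $t$ so that both terms are at most $t/4$. As $h(y)\geq t\geq2$, the claim follows.

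\textit{\textbf{Claim 2:} We have $Qh\leq h-1$ on $\{D\geq t\}$.}

Let $D(x)\geq t$. Run the $G_2$-walk from $x$ until the first time $\sigma$ at which its depth is $t$, and let $Y$ be its position at that time. Then $\sigma\leq\tau_2(x)$. The operator $Q$ is an average over elements of $G_1$, so Lemma \ref{lem_coupling} and Claim 1 give
\[
Qh(x)\leq\EE\big[\sigma+Qh(Y)\big]\leq\EE\big[\sigma+h(Y)\big]-1=h(x)-1 .
\]
This proves the claim.

By Lemma \ref{lem_linear}, one step of the Markov chain with operator $Q$ changes $h$ by at most $M=C_12^Jt$. Put $\beta=1/(2M^2)$. The inequality $e^z\leq1+z+z^2$ for $|z|\leq1$ and Claim 2 give
\[
Qe^{\beta h}\leq(1-\beta+\beta^2M^2)\,e^{\beta h}\leq e^{-\beta/2}e^{\beta h}\quad\text{outside }K'.
\]
Let $N$ be the first time at which this chain, started at $x$, lies in $K'$. Optional stopping yields $\EE\,e^{\beta N/2}\leq e^{\beta h(x)}$. The chain is the $G_1$-walk observed at random times with gaps at most $2^Jt$, so $\tau'(x)\leq2^JtN$. We take $\theta=\beta/(2^{J+1}t)$ and conclude by Lemma \ref{lem_locally_bounded}.
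\end{proof}

\subsection{A common function for all the factors}

\begin{proof}[Proof of Theorem \ref{thm_recurrence}]
With the notation of Lemma \ref{lem_exponential}, put
\[
V(x)=\EE\,e^{\theta\tau'(x)} .
\]
It is bounded on bounded sets and satisfies $V\geq e^{\theta(D-t)}$, which gives (1). Outside $K'$ we have $P_1V=e^{-\theta}V$, and on $K'$ we have $V=1$. So there is a constant $b$ with
\begin{equation}\label{eq_drift_one}
e^{-\theta}V\leq P_1V\leq e^{-\theta}V+b .
\end{equation}

We prove (2). For $g\in S_1'$, Lemma \ref{lem_coupling} with $\sigma=\tau'(x)$ gives $V(xg)\leq V(x)\sup_{K'S}V$. For $g\in S_1$, the set $gS_1$ lies in the closure of $S_1^2$, which is a compact subset of $S_1^3$. By Lemma \ref{lem_basic}(1) and \eqref{eq_drift_one}, there is a constant $c$ with
\[
V(xg)\leq e^\theta P_1V(xg)\leq c\,P_1^3V(x)\leq c(1+b)^3V(x).
\]
Hence there is $C$ such that $V(xg)\leq CV(x)$ for all $g\in S$. This proves (2), and it also gives $V\leq C\,AV$.

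Next, $V$ is integrable. Put $b'=b/(1-e^{-\theta})$. By \eqref{eq_drift_one} and the invariance of $\nu$, for every $M$ and $s$,
\[
\int\min(V,M)\,d\nu\leq\int\min(e^{-\theta s}V+b',M)\,d\nu .
\]
Letting $s\to\infty$ and then $M\to\infty$ gives $I:=\int V\,d\nu\leq b'$.

Now fix $i\neq1$, and choose an integer $t'>t$ with $e^{\theta(t'-t)}\geq4CI$. By Lemma \ref{lem_basic}(2) and (3), $AP_i^RV$ converges to $I$ uniformly on bounded sets as $R\to\infty$. Since $P_i^RV\leq C\,AP_i^RV$, we can fix $R\geq1$ such that
\[
P_i^RV\leq2CI\quad\text{on }\{D\leq t'\}.
\]
In particular $P_i^RV\leq V/2$ on $\{D=t'\}$. Let $D(x)\geq t'$. Run the $G_1$-walk from $x$ until the first time $\sigma$ at which its depth is $t'$, and let $Y$ be its position at that time. Then $\sigma\leq\tau'(x)$, and Lemma \ref{lem_coupling} gives
\[
P_i^RV(x)\leq\EE\big[e^{\theta\sigma}P_i^RV(Y)\big]\leq\tfrac12\,\EE\big[e^{\theta\sigma}V(Y)\big]=\tfrac12V(x).
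\]
Thus $P_i^RV\leq V/2+2CI$ everywhere.

We iterate this inequality, and use $P_iV\leq CV$ for the remaining steps. Together with \eqref{eq_drift_one}, this gives constants $C'$ and $\lambda<1$ with $P_i^sV\leq C'(\lambda^sV+1)$ for all $i$ and $s$. Applying these $n$ inequalities in turn proves (3).
\end{proof}

For $T\geq1$ we define the \textbf{\textit{thick part}}
\[
Y_T=\{x\in\Lambda\mid V(x)\leq T\}.
\]
By (1), the set $Y_T$ lies in a bounded neighbourhood of $\Gamma$. By (2), the points of $\Lambda$ in any given neighbourhood of $\Gamma$ lie in $Y_T$ for $T$ large. For a finite set $\sigma\subseteq\Lambda$, we write $V(\sigma)$ for the maximum of $V$ on $\sigma$.

\section{The pushing map}\label{section_pushing}

\subsection{Colouring a simplicial complex}\label{subsection_colouring}
Let $L$ be a simplicial complex of dimension at most $n-1$ whose vertices are totally ordered. Put
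\[
a_j=\frac j{n+1}\quad(1\leq j\leq n),\qquad\eta=\frac1{2(n+1)}.
\]
Let $y$ be a point of a simplex with vertices $x_0<\dots<x_k$, with barycentric coordinates $y_0,\dots,y_k$. Its \textbf{\textit{partial sums}} are $s_l=y_0+\dots+y_{l-1}$, for $0\leq l\leq k+1$. We define:
\begin{itemize}
\item $v_j(y)$ to be the vertex $x_l$ such that $s_l<a_j\leq s_{l+1}$;
\item $\delta_j(y)$ to be the distance from $a_j$ to the set $\{s_0,\dots,s_{k+1}\}$.
\end{itemize}
Neither depends on the choice of the simplex containing $y$.

\begin{lem}\label{lem_colouring}
\begin{enumerate}
\item For every $y\in L$ there is $j$ with $\delta_j(y)\geq\eta$.
\item Let $y,y'$ lie in a common simplex, and assume that their partial sums differ by at most $\varepsilon$. Then $|\delta_j(y)-\delta_j(y')|\leq\varepsilon$. If moreover $\delta_j(y)>\varepsilon$, then $v_j(y)=v_j(y')$.
\end{enumerate}
\end{lem}
\begin{proof}
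The sums $s_0=0$ and $s_{k+1}=1$ are at distance at least $2\eta$ from every $a_j$. Each of the other $k\leq n-1$ sums is at distance less than $\eta$ from at most one $a_j$. This proves (1), and (2) is immediate from the definitions.
\end{proof}

The partial sums identify a $k$-simplex with $\{0\leq s_1\leq\dots\leq s_k\leq1\}$. Cutting it along the hyperplanes $Ns_l\in\ZZ$ and $N(s_l-s_{l'})\in\ZZ$ divides it into $N^k$ simplices. These subdivisions agree on faces and form the \textbf{\textit{edgewise subdivision}} $L_N$ of $L$, see \cite{EG}. The partial sums of a vertex of $L_N$ are multiples of $1/N$, and those of adjacent vertices differ by at most $1/N$.

\subsection{Construction of the map}

\begin{prop}\label{prop_pushing}
Let $r\geq3$ and let $L$ be the $(n-1)$-skeleton of $\VR_r(\Lambda)$. There are an integer $N\geq2$, constants $B$ and $R\geq r$, and a simplicial map $\Phi:L_N\to L$ with the following properties. For every simplex $\sigma$ of $L$ and every vertex $y$ of $L_N$ lying in $\sigma$:
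\begin{enumerate}
\item $\Phi(y)$ is within distance $R$ of every vertex of $\sigma$;
\item $V(\Phi(y))\leq N^{-2}V(\sigma)+B$.
\end{enumerate}
\end{prop}

\begin{proof}
Order $\Lambda$ arbitrarily. Let $M$ bound the cardinality of the balls of radius $r$ in $\Lambda$, and let $N$ be a multiple of $n+1$, to be chosen later. For each $x\in\Lambda$ and each $j$, we will choose a path $w^{j,x}_0=e,w^{j,x}_1,\dots,w^{j,x}_N$ in $G_j$ with increments in $S_j$.

A \emph{datum} consists of points $x^1,\dots,x^n\in\Lambda$ at mutual distance at most $r$ and of times $t_1,\dots,t_n\in\{0,\dots,N\}$. To a datum we associate the following points of $G$:
\[
p_0=(x^1_1,x^2_2,\dots,x^n_n),\qquad p_j=p_{j-1}\,w^{j,x^j}_{t_j}\quad(1\leq j\leq n).
\]
Given $j$ and $x$, there are at most $H=M^n(N+1)^n$ data with $x^j=x$.

\textit{\textbf{Claim:} The paths can be chosen so that, for all data and all $j$,}
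\begin{equation}\label{eq_choice}
V(p_j)\leq2HC_0\big(\lambda^{t_j}V(p_{j-1})+1\big).
\end{equation}

We argue by induction on $j$. The points $p_{j-1}$ are determined by the earlier choices. Fix $x$ and let $w^{j,x}$ be a random walk with step law $\mu_j$. For each datum with $x^j=x$, Theorem \ref{thm_recurrence}(3) and Markov's inequality show that \eqref{eq_choice} fails with probability at most $1/(2H)$. So some path satisfies \eqref{eq_choice} for all these data at once. This proves the claim.

Let $y$ be a vertex of $L_N$ lying in a simplex $\sigma$. Consider the datum
\[
x^j=v_j(y),\qquad t_j=t_j(y):=\max\{N\delta_j(y)-1,0\},
\]
and define $\Phi(y)=q(p_n)$. The $j$-th coordinate of $\Phi(y)$ is
\[
q_j\big(v_j(y)_j\;w^{j,v_j(y)}_{t_j(y)}\big).
\]
Hence (1) holds with $R=r+N+1$.

Let $y$ and $y'$ be adjacent in $L_N$. If $t_j(y)=t_j(y')=0$, the $j$-th coordinates of $\Phi(y)$ and $\Phi(y')$ are those of two vertices of a simplex of $L$, so they are at distance at most $r$. Otherwise, say $t_j(y)>0$. Then $\delta_j(y)\geq2/N$, and Lemma \ref{lem_colouring}(2) gives $v_j(y)=v_j(y')$ and $|t_j(y)-t_j(y')|\leq1$. So the two coordinates are at distance at most $3\leq r$. Therefore $\Phi$ is a simplicial map to $L$.

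Finally, \eqref{eq_choice} gives
\[
V(p_n)\leq(2HC_0)^n\big(\lambda^{t_1+\dots+t_n}V(p_0)+n\big).
\]
By Theorem \ref{thm_recurrence}(2), we have $V(p_0)\leq C_0^rV(\sigma)$ and $V(\Phi(y))\leq C_0V(p_n)$. By Lemma \ref{lem_colouring}(1), some $t_j$ is at least $\eta N-1$. Since $H$ is polynomial in $N$, property (2) holds when $N$ is large enough.
\end{proof}

We regard $\Phi$ as a continuous self-map of $L$, so that it can be iterated. By (2), for every simplex $\sigma$ and every $p\geq0$, the vertices of the subcomplex $\Phi^p(\sigma)$ satisfy
\begin{equation}\label{eq_iterate}
V\leq N^{-2p}V(\sigma)+2B .
\end{equation}

\section{Finiteness properties}\label{section_finiteness}

\begin{thm}\label{thm_finiteness}
If $1\leq m\leq n-1$ and $G$ is of type $C_m$, then $\Gamma$ is of type $F_m$.
\end{thm}

\begin{proof}
We verify the condition of Theorem \ref{thm_brown}. Fix $r_0$. The net $\Lambda$ is coarsely equivalent to $G$. So there is $r\geq\max\{r_0+2,3\}$ such that every sphere of dimension at most $m-1$ in $\VR_{r_0+2}(\Lambda)$ is null-homotopic in $\VR_r(\Lambda)$.

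Take $L$, $\Phi$, $B$ and $R$ from Proposition \ref{prop_pushing}, and choose $T>2B$ such that $q(\Gamma)\subseteq Y_T$. Let $L(T)$ be the full subcomplex of $L$ on $Y_T$, and put $Z=\VR_{2R}(Y_T)$.

By Proposition \ref{prop_pushing}(2), we have $\Phi(L(T))\subseteq L(T)$. By Proposition \ref{prop_pushing}(1), for each simplex $\sigma$ of $L(T)$, both $\sigma$ and $\Phi(\sigma)$ lie in one simplex of $Z$. Hence the restriction of $\Phi$ to $L(T)$ is homotopic in $Z$ to the inclusion, by a linear homotopy.

Let $f$ be a map from a sphere of dimension $k\leq m-1$ to $\VR_{r_0+2}(Y_T)$. After a homotopy, its image lies in the $k$-skeleton, and hence in $L(T)$. It is null-homotopic in $\VR_r(\Lambda)$. Since $k+1\leq n-1$, cellular approximation extends it to a map $F$ from the $(k+1)$-ball to $L$. The image of $F$ lies in a finite subcomplex. By \eqref{eq_iterate}, the image of $\Phi^p\circ F$ lies in $L(T)$ for $p$ large, so $\Phi^p\circ f$ is null-homotopic in $Z$. On the other hand,
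\[
f\simeq\Phi\circ f\simeq\dots\simeq\Phi^p\circ f\quad\text{in }Z .
\]
Thus $f$ is null-homotopic in $Z$.

Choose a map $\pi:Y_T\to\Gamma$ moving points a bounded distance. For some $r'$, the maps $q$ and $\pi$ induce simplicial maps
\[
\VR_{r_0}(\Gamma)\longrightarrow\VR_{r_0+2}(Y_T)\subseteq Z\longrightarrow\VR_{r'}(\Gamma).
\]
If $r'$ is large enough, their composition is linearly homotopic to the inclusion. Hence every sphere of dimension at most $m-1$ in $\VR_{r_0}(\Gamma)$ is null-homotopic in $\VR_{r'}(\Gamma)$.
\end{proof}

\section{Dehn functions}\label{section_dehn}

In this section $n\geq3$ and each $G_i$ acts geometrically on a proper CAT(0) space. Then $G$ is quasi-isometric to the product $X$ of these spaces, and $\Gamma$ is finitely presented by Theorem \ref{thm_finiteness}.

\begin{thm}\label{thm_dehn}
The Dehn function of $\Gamma$ is at most quadratic.
\end{thm}

The proof has two steps. We first fill a loop by a disc on which $V$ is bounded on average. We then show that a triangle $\sigma$ can be moved to the thick part at a cost proportional to $V(\sigma)$.

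\subsection{Random fillings}
For $\ell$ a power of $2$, put $\square_\ell=[0,\ell]^2$.

\begin{prop}\label{prop_random_filling}
For every $r_0$ there are $r\geq3$ and $C$ with the following property. Let $c:\partial\square_\ell\cap\ZZ^2\to\Gamma$ send consecutive points to points at distance at most $r_0$. Then there is a map $F:\square_\ell\cap\ZZ^2\to\Lambda$ such that:
\begin{enumerate}
\item the four corners of every unit square are sent to a set of diameter at most $r$;
\item $d(F(y),c(y))\leq C$ for $y\in\partial\square_\ell\cap\ZZ^2$;
\item $\sum_yV(F(y))\leq C\ell^2$.
\end{enumerate}
\end{prop}

\begin{proof}
All constants in this proof are independent of $\ell$ and $c$. Coning off the loop by geodesics in $X$, and returning to $G$ by a quasi-isometry, we extend $c$ to a map $f:\square_\ell\to G$ with
\begin{equation}\label{eq_lipschitz}
d(f(y),f(y'))\leq C_3(\|y-y'\|+1).
\end{equation}

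Put $s(y)=1+\operatorname{dist}(y,\partial\square_\ell)$. Tile $\square_\ell$ by the maximal dyadic squares $W$ whose side lies between $1$ and $\max\{1,\operatorname{dist}(W,\partial\square_\ell)\}$. Adjacent tiles have comparable sides. Cone each tile from its centre over the corners of tiles lying on its boundary. This gives a triangulation whose triangles have finitely many shapes up to similarity, and in which a triangle containing $y$ has diameter comparable to $s(y)$. Order its vertices. Since $2\leq n-1$, Subsection \ref{subsection_colouring} applies to it. On a triangle containing $y$, the functions $\delta_j$ are Lipschitz with constant $O(1/s(y))$.

For a parameter $\kappa>0$, define
\begin{align*}
b_j(y)&=\min\{1,\,2\delta_j(y)/\eta\},\\
\pi_j(y)&=(1-b_j(y))\,y+b_j(y)\,v_j(y),\\
t_j(y)&=\big\lfloor\kappa\,s(v_j(y))\,\max\{\delta_j(y)-\eta/2,\,0\}\big\rfloor .
\end{align*}
The map $\pi_j$ sends each triangle to itself. It is uniformly Lipschitz, because $b_j$ vanishes wherever $v_j$ jumps. Moreover $\pi_j(y)=v_j(y)$ when $\delta_j(y)\geq\eta/2$.

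Take independent random walks $w^{j,v}$ with step law $\mu_j$, one for each $j$ and each vertex $v$ of the triangulation. Put
\[
z(y)=\big(f(\pi_j(y))_j\big)_{1\leq j\leq n},\qquad
F(y)=q\Big(z(y)\,w^{1,v_1(y)}_{t_1(y)}\cdots w^{n,v_n(y)}_{t_n(y)}\Big).
\]

We first choose $\kappa$. By \eqref{eq_lipschitz}, the point $z(y)$ is within distance $O(s(y))$ of $\Gamma$. So $V(z(y))\leq e^{C_4s(y)}$, with $C_4$ independent of $\kappa$. By Lemma \ref{lem_colouring}(1), some $t_j(y)$ is at least $c_0\kappa s(y)-1$, for a constant $c_0>0$. Fix $\kappa$ with $\lambda^{c_0\kappa}\leq e^{-C_4}$. The $n$ walks that occur in $F(y)$ are independent, so Theorem \ref{thm_recurrence} gives
\[
\EE\,V(F(y))\leq C_0\,P_1^{t_1(y)}\cdots P_n^{t_n(y)}V(z(y))\leq C_0^2(\lambda^{-1}+1).
\]
Hence (3) holds for some realization of the walks.

Properties (1) and (2) hold for every realization. On $\partial\square_\ell$ we have $s=1$, so $\|\pi_j(y)-y\|$ and $t_j(y)$ are bounded there. This gives (2).

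For (1), a segment of length at most $2$ meets a bounded number of triangles. It therefore suffices to bound the distance between the $j$-th coordinates of $F(y)$ and $F(y')$ when $y,y'$ lie in one triangle and $\|y-y'\|\leq2$. There are two cases.
\begin{itemize}
\item Suppose $\delta_j\geq\eta/2$ on the segment $[y,y']$. Then $v_j$ and $\pi_j$ are constant on it, and $|t_j(y)-t_j(y')|$ is bounded. The two coordinates come from the same path at nearby times.
\item Otherwise $\delta_j\leq\eta/2+O(1/s(y))$ on the segment. Then $t_j(y)$ and $t_j(y')$ are both bounded, and we conclude by \eqref{eq_lipschitz} and the Lipschitz property of $\pi_j$.
\end{itemize}
This proves (1).
\end{proof}

\subsection{Moving a filling to the thick part}
For a closed edge path $c$ in a simplicial complex $Z$, let $\Area_Z(c)$ be the least number of triangles needed to contract it. Backtracks and constant steps are removed at no cost. A closed path with $k$ edges contained in a simplex has area at most $k$.

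\begin{prop}\label{prop_retraction}
Let $r\geq3$ and $T_0\geq1$. There are constants $T,R,C$ and a map $\rho$ from the edge paths of $\VR_r(\Lambda)$ to those of $Z=\VR_{2R}(Y_T)$, compatible with concatenation and reversal, such that:
\begin{enumerate}
\item $\rho$ fixes the paths whose vertices lie in $Y_{T_0}$;
\item $\Area_Z(\rho(\partial\sigma))\leq CV(\sigma)$ for every triangle $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\Phi$, $N$, $B$ and $R$ from Proposition \ref{prop_pushing}. As $n\geq3$, the map $\Phi$ is defined on triangles. Put $T=2\max\{T_0,2B\}$. For a simplex $\sigma$ of dimension at most $2$, let $p(\sigma)$ be the least integer $p\geq0$ with $N^{-2p}V(\sigma)\leq T/2$. Then $N^{2p(\sigma)}\leq N^2V(\sigma)$, and $p(\sigma')\leq p(\sigma)$ for every face $\sigma'$ of $\sigma$. By \eqref{eq_iterate}, we have $\Phi^p(\sigma)\subseteq Z$ for all $p\geq p(\sigma)$.

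For a vertex $x$ and $p\geq p(x)$, let $J_p(x)$ be the edge path
\[
\Phi^{p(x)}(x),\ \Phi^{p(x)+1}(x),\ \dots,\ \Phi^p(x)
\]
of $Z$. For an edge $e$ from $x$ to $y$, the image $\Phi^p(e)$ is an edge path with at most $N^p$ edges. For $p\geq p(e)$ we put
\[
\rho_p(e)=J_p(x)\cdot\Phi^p(e)\cdot J_p(y)^{-1},
\]
and we define $\rho(e)=\rho_{p(e)}(e)$. Property (1) holds, because $p(e)=0$ for edges with endpoints in $Y_{T_0}$.

Let $p\geq p(e)$ and let $e'$ be an edge of $\Phi^p(e)$. Joining the endpoints of $e'$ to those of $\Phi(e')$ gives a closed path with at most $N+3$ edges, contained in a simplex of $Z$. Hence $\rho_p(e)$ is deformed to $\rho_{p+1}(e)$ using at most $(N+3)N^p$ triangles.

Now let $\sigma$ be a triangle and put $p=p(\sigma)$. Summing the above bounds, we deform $\rho(\partial\sigma)$ to $\rho_p(\partial\sigma)$ using at most $3(N+3)N^p$ triangles. After removing backtracks, $\rho_p(\partial\sigma)$ is a conjugate of $\Phi^p(\partial\sigma)$. This last loop has area at most $N^{2p}$ in $\Phi^p(\sigma)$, because $\Phi$ divides each triangle into $N^2$ triangles. The total is at most $(3N+10)N^2V(\sigma)$, which proves (2).
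\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dehn}]
Fix a finite presentation of $\Gamma$, and let $r_0$ bound $|\gamma|$ for its generators $\gamma$. Consider a word representing the identity. After adding constant steps, it defines a map $c$ as in Proposition \ref{prop_random_filling}, with $\ell$ comparable to its length.

Let $F$ be given by that proposition, and cut each unit square along a diagonal. We obtain a simplicial disc in $\VR_r(\Lambda)$. Its boundary $c'$ stays at bounded distance from $c$, so it lies in $Y_{T_0}$ for a constant $T_0$. Each grid point belongs to at most eight triangles. By Proposition \ref{prop_retraction},
\[
\Area_Z(c')=\Area_Z(\rho(c'))\leq C\sum_\sigma V(F(\sigma))=O(\ell^2),
\]
where the sum runs over the triangles of the grid.

Choose a map $\pi:Y_T\to\Gamma$ moving points a bounded distance. The metric $d$ is proper on $\Gamma$. So the images of the endpoints of an edge of $Z$ can be joined by a word of bounded length, and the boundary of a triangle of $Z$ then becomes a word of bounded area. Thus the word associated with $c'$ has area $O(\ell^2)$. It differs from the original word by $O(\ell)$ loops of bounded length, which completes the proof.
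\end{proof}

\section{Applications}\label{section_applications}

\begin{proof}[Proof of Corollary \ref{intro_trees}]
The group $G$ acts geometrically on the product of the trees, so it is of type $C_m$ for all $m$. By Theorem \ref{thm_finiteness}, the lattice is of type $F_{n-1}$. Gandini \cite{Gandini} proved that a non-uniform lattice on a locally finite contractible complex of dimension $n$ is not of type $FP_n$. In particular it is not of type $F_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro_arithmetic}]
Let $G$ be the product of the non-compact groups $\mathbf G(k_v)$, for $v\in\Sigma$. Each factor acts geometrically on a symmetric space or a Bruhat--Tits building. The group $\mathbf G(\mathcal O_\Sigma)$ is a lattice in $G$, and it is irreducible by strong approximation, see \cite[Chapters I and II]{Margulis}. Theorem \ref{thm_dehn} applies.
\end{proof}

We end with lattices obtained from a commensurator by an HNN extension, a construction studied in \cite{LM,Hughes}.

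\begin{exm}\label{exm_hnn}
Let $\Gamma_0<G_1\times G_2$ and $g\in G_1\times G_2$ be one of the following:
\begin{itemize}
\item $\Gamma_0=\SL_2(\ZZ[\sqrt2])$ in $\SL_2(\RR)^2$, with $g=\operatorname{diag}(3,1/3)$;
\item $\Gamma_0=\SL_2(\FF_q[x,x^{-1}])$ in $\SL_2(\FF_q((x)))\times\SL_2(\FF_q((x^{-1})))$, with $g=\operatorname{diag}(x+1,(x+1)^{-1})$.
\end{itemize}
The element $g$ commensurates $\Gamma_0$. The group $\langle\Gamma_0,g\rangle$ is dense in $G_1\times G_2$, since it meets the upper and the lower unipotent subgroups in dense subgroups. Form the HNN extension
\[
\Gamma=\big\langle\Gamma_0,\,u \;\big|\; u\gamma u^{-1}=g\gamma g^{-1}\ \text{ for }\gamma\in\Gamma_0\cap g^{-1}\Gamma_0g\big\rangle .
\]
Its Bass--Serre tree $\mathcal T$ is locally finite. Let $G_3$ be the closure of the image of $\Gamma$ in $\Aut(\mathcal T)$, and let $U<G_3$ be the stabilizer of the base vertex. Sending $u$ to $g$ maps $\Gamma$ densely into $G_1\times G_2$.

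The resulting homomorphism $\Gamma\to G_1\times G_2\times G_3$ is injective, and the preimage of $G_1\times G_2\times U$ is $\Gamma_0$. As $\Gamma$ is dense in $G_3$, it is a non-uniform lattice. Every open subgroup of $U$ contains the image of a finite index subgroup of $\Gamma_0$, and such a subgroup is dense in $G_1$ and in $G_2$. Hence, for $i=1,2$, the closure of $\Gamma$ in $G_i\times G_3$ contains $G_i$. So $\Gamma$ is irreducible.

By Theorems \ref{thm_finiteness} and \ref{thm_dehn}, the group $\Gamma$ is finitely presented with at most quadratic Dehn function. In contrast, $\Gamma_0$ has exponential Dehn function in the first case \cite{LP}, and is not finitely presented in the second \cite{Stuhler}.
\end{exm}

\end{document}
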